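\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}

\newcommand{\scl}{{\rm scl}}
\newcommand{\Fill}{{\rm fill}}
\newcommand{\length}{{\it length}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Values of stable commutator length in a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{center}{\bf Abstract. } We show that stable commutator length in a word-hyperbolic group can be computed to any prescribed accuracy from a presentation of the group. The same holds for the $\ell^1$-seminorm on homology, hence for the simplicial volume of closed negatively curved manifolds. We also show that, unlike in free groups, stable commutator length in a hyperbolic group can be irrational: algebraic numbers of every degree $r\geq 3$ occur. The algorithm comes from a sparse random version of Rips and Sela's canonical cylinders, which we use, after Delzant and Dahmani--Fujiwara, to trade large triangles for small ones.
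\end{center}

Let $G$ be a group. The commutator length ${\rm cl}(g)$ of an element $g\in[G,G]$ is the least number of commutators whose product is $g$.

This paper is about the stable version of this length when $G$ is word-hyperbolic. We ask whether it can be computed, and whether it is rational.

\begin{defi}[Stable commutator length, $\ell^1$-seminorm]
For $g\in [G,G]$ one sets $\scl(g)=\lim_k {\rm cl}(g^k)/k$. This extends by homogeneity to elements that have a nontrivial power in $[G,G]$. For $\alpha\in H_n(G;\R)$, the seminorm $\|\alpha\|$ is the infimum of the $\ell^1$-norms of the cycles of the bar complex that represent $\alpha$.
\end{defi}

Calegari \cite{C2} proved that in a free group $\scl$ is rational and is computed by linear programming. His theorem has been extended to various graphs of groups, notably by Chen \cite{Ch}. Gromov had raised the question of rationality for finitely presented groups \cite[6.C]{G2}. Zhuang \cite{Z} found transcendental values, and Fournier-Facio and Lodha \cite{FL} found algebraic irrational ones. Their examples are built from Thompson-like groups, which are far from hyperbolic.

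Upper bounds for $\scl$ and for simplicial volume can be enumerated \cite{H,HL}, so the difficulty in computing them is to certify lower bounds. In a hyperbolic group, the gap theorem of Calegari and Fujiwara \cite{CF} and the straightening of Mineyev \cite{M} give lower bounds, but with a loss that does not tend to zero. To our knowledge both questions have remained open for hyperbolic groups. We answer the first positively and the second negatively.

\begin{theo}\label{theo;compute}
There is an algorithm whose input is a finite presentation of a hyperbolic group $G$, a rational $\varepsilon>0$, and either an element $g\in[G,G]$ or a rational cycle representing a class $\alpha\in H_n(G;\R)$ with $n\geq 2$, and whose output is a rational number within $\varepsilon$ of $\scl(g)$, respectively of $\|\alpha\|$.
\end{theo}

More precisely, allowing only simplices of diameter at most $D$ changes $\|\alpha\|$ by a factor $1+O(\log D/D)$ (Proposition \ref{prop;rate}).

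The simplicial volume of a closed oriented manifold is the seminorm of the image of its fundamental class in the homology of its fundamental group \cite{G1}. A triangulation provides both a presentation and a cycle, so we obtain:

\begin{coro}
The simplicial volume of a closed oriented triangulated manifold with hyperbolic fundamental group can be computed to any prescribed accuracy.
\end{coro}

The approximation in Theorem \ref{theo;compute} cannot be replaced by one finite rational linear program, as it can in free groups.

\begin{theo}\label{theo;irrational}
Let $r\geq 3$ and let $\beta>1$ be the positive root of $X^r-X^{r-1}-\dots-X-1$. For every large enough integer $L$, there are a torsion-free hyperbolic group and an element $g$ in it with
$$\scl(g)=1+\frac{\beta-1}{L}.$$
This number is algebraic of degree $r$.
\end{theo}

Theorem \ref{theo;compute} follows the strategy of Delzant \cite{De}, which Dahmani and Fujiwara \cite{DF} carried over to curve complexes. The canonical cylinders \cite{RS} of the three sides of a triangle agree outside a bounded hole, and by cutting along their common slices one replaces arbitrarily long edges by short ones. Two features of this argument are obstacles for us. The size of the holes depends on the number of triangles, and we have no bound on that number. Moreover each hole contributes many pieces, while we cannot lose any constant factor.

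To remove the first obstacle we draw the cylinders at random, using an averaging procedure of Mineyev \cite{M}. To remove the second we make them so sparse that most holes are empty. A large triangle is then replaced, with high probability, by at most one small triangle. Mineyev's averaging was already combined with Delzant's argument by Lazarovich \cite{L}, and cylinders whose holes have uniform size were constructed for residually finite hyperbolic groups by Petyt, Spriano and Zalloum \cite{PSZ}.

Sections \ref{sec;cyl} and \ref{sec;compute} contain this argument. Section \ref{sec;irr} proves Theorem \ref{theo;irrational} and can be read independently. Its irrational numbers come from the letter frequencies of a substitution. A link between aperiodic tilings and seminorms on second homology appears in \cite{CGG}. We do not decide whether $\scl$ is rational in closed surface groups, nor whether it can be transcendental in a hyperbolic group.

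\section{Sparse canonical cylinders}\label{sec;cyl}

We fix a finite generating set of $G$. We write $d$ for the distance in the Cayley graph, $B(v,\rho)$ for the set of vertices at distance at most $\rho$ from $v$, and $(x\cdot y)_v$ for the Gromov product. Let $\delta\geq 1$ be an integer such that, in any geodesic triangle $(v,x,y)$, two points of $[v,x]$ and $[v,y]$ at the same distance $\rho\leq (x\cdot y)_v$ from $v$ are $\delta$-close. In particular $d(v,[x,y])\leq (x\cdot y)_v+\delta$. We set
$$\ell=10\delta,\qquad e=11\delta,\qquad R=100\delta .$$
In Sections \ref{sec;cyl} and \ref{sec;compute}, $C>0$ and $\theta\in(0,1)$ denote constants that can be computed from $\delta$, the number of generators, and the degree $n$ when there is one. The value of $C$ may change from line to line.

Let $\Ch_*$ be the complex of real oriented chains of the full simplex with vertex set $G$, with its $\ell^1$-norm. Thus $\langle x_0,\dots,x_n\rangle$ is alternating in the $x_i$, and has norm $1$ if they are distinct. The simplices of diameter at most $D$ span a subcomplex $\Ch^D_*$. The \emph{length} of a $1$-chain $\sum c_i\langle x_i,y_i\rangle$, written with distinct edges, is $\sum |c_i|\,d(x_i,y_i)$.

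The first lemma is due to Mineyev \cite{M}. We include a proof since we need its constants to be computable.

\begin{lemma}[Directions]\label{lem;dir}
To each pair of vertices $v,x$ with $d(v,x)>\ell$ one can equivariantly associate a probability measure $\nu_v(x)$ on $G$, so that:
\begin{itemize}
\item[(i)] if $p$ is the point at distance $\ell$ from $v$ on a geodesic $[v,x]$, then $\nu_v(x)$ is supported in $B(p,2\delta)$;
\item[(ii)] $\|\nu_v(x)-\nu_v(x')\|\leq C\theta^{(x\cdot x')_v}$.
\end{itemize}
\end{lemma}

{\it Proof. } Call \emph{level $i$} the sphere of radius $i\ell$ about $v$. For $w$ with $d(v,w)>\ell$, let $i$ be the largest integer with $i\ell<d(v,w)$. Let $A(w)$ be the set of vertices of level $i$ that are $\delta$-close to the point of level $i$ of some geodesic $[v,w]$. Consider the Markov chain that jumps from $w$ to a uniform point of $A(w)$, and stops at level $1$. Let $\nu_v(x)$ be its final distribution when it starts at $x$.

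Fix a geodesic $[v,x]$ and let $p_i$ be its point of level $i$. If $w$ is at level $i+1$ and $d(w,p_{i+1})\leq 3\delta$, then $(w\cdot p_{i+1})_v\geq i\ell$, and therefore
\begin{equation}\label{eq;step}
p_i\in A(w)\subset B(p_i,2\delta).
\end{equation}
The first jump from $x$ also lands $2\delta$-close to the corresponding $p_i$. By induction all the jumps do, which gives $(i)$.

Suppose that $(x\cdot x')_v\geq m\ell$ with $m\geq 1$. At each level $i\leq m$, the chain started at $x'$ is $3\delta$-close to $p_i$. Let $K=|B(1,2\delta)|$. By (\ref{eq;step}), in each of their last $m-1$ jumps, and whatever their positions, both chains go to $p_i$ with probability at least $1/K$. They can thus be coupled so as to end at the same point with probability at least $1-(1-1/K)^{m-1}$. This gives $(ii)$. $\square$

\begin{defi}[Weights]
Let $x,y,v\in G$. If $v$ is at distance at most $R$ from $x$ or from $y$, set $f_{x,y}(v)=0$. Otherwise let $f_{x,y}(v)$ be the probability that two independent points with laws $\nu_v(x)$ and $\nu_v(y)$ are at distance at least $16\delta$.
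\end{defi}

\begin{lemma}[Properties of weights]\label{lem;weights}
The weights are equivariant, $f_{x,y}=f_{y,x}$, and:
\begin{itemize}
\item[(i)] if $v$ is on a geodesic $[x,y]$, at distance more than $R$ from both ends, then $f_{x,y}(v)=1$;
\item[(ii)] if $f_{x,y}(v)>0$ then $(x\cdot y)_v<\ell$, so $v$ is $e$-close to every geodesic $[x,y]$;
\item[(iii)] $|f_{x,y}(v)-f_{x,z}(v)|\leq C\theta^{(y\cdot z)_v}$.
\end{itemize}
\end{lemma}

{\it Proof. } By Lemma \ref{lem;dir}$(i)$, the two random points are at distance at least $2\ell-4\delta=16\delta$ when $v\in[x,y]$, and at most $5\delta$ when $(x\cdot y)_v\geq\ell$. This proves $(i)$ and $(ii)$. For $(iii)$ we may assume, after enlarging $C$, that $(y\cdot z)_v>R$. Then $y$ and $z$ are at distance more than $R$ from $v$, and the difference is at most $\|\nu_v(y)-\nu_v(z)\|$. $\square$

\medskip

We now fix a density $\lambda$ with $0<\lambda\leq 1/(2|B(1,R)|)$. Let $(U_v)_{v\in G}$ be independent random variables, uniform in $[0,1]$.

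\begin{defi}[Sparse cylinders, compare \cite{RS,DF}]
A vertex $v$ is a \emph{mark} if $U_v<\lambda$ and $U_w\geq\lambda$ for every other $w\in B(v,R)$. The \emph{cylinder} $Cyl(x,y)$ is the set of marks $v$ with $U_v<\lambda f_{x,y}(v)$.
\end{defi}

Each vertex is a mark with probability at least $\lambda/2$. A cylinder lies in the $e$-neighborhood of any geodesic $[x,y]$, and its points are at distance more than $R$ from each other and from $x$ and $y$. So for $v\in Cyl(x,y)$, and any other $w\in Cyl(x,y)\cup\{x,y\}$,
\begin{equation}\label{eq;order}
|d(x,v)-d(x,w)|\ \geq\ d(v,w)-4e\ >\ \max\{4\ell,\ d(v,w)/2\}.
\end{equation}
List the points $v_1,\dots,v_m$ of $Cyl(x,y)$ by increasing distance from $x$. This is the order of their projections on $[x,y]$, hence also the order by decreasing distance from $y$. The \emph{canonical path}
$$p(x,y)=\langle x,v_1\rangle+\langle v_1,v_2\rangle+\dots+\langle v_m,y\rangle$$
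therefore satisfies $p(y,x)=-p(x,y)$. It is $\langle x,y\rangle$ when the cylinder is empty.

\begin{theo}\label{theo;triangle}
Let $x,y,z$ be distinct vertices and let $Z=p(x,y)+p(y,z)+p(z,x)$. Call a vertex \emph{odd} if it lies in exactly one or in all three of the cylinders of this triangle, and let $N$ be the number of odd vertices. Then:
\begin{itemize}
\item[(i)] $\|Z\|\leq 3+9N$;
\item[(ii)] $\E(N)\leq C\lambda$;
\item[(iii)] $\Prob(\length(Z)>t)\leq C\exp(-\lambda t/C)$ for all $t\geq 0$.
\end{itemize}
\end{theo}

The odd vertices play the part of the holes in \cite{DF}. Note that $C$ depends neither on the triangle nor on $\lambda$.

\subsection{Proof of Theorem \ref{theo;triangle}}

For $(i)$, delete the odd vertices from the three paths. Let $V_x$ be the set of remaining vertices that lie in $Cyl(x,y)\cap Cyl(x,z)$, and define $V_y,V_z$ similarly. What remains of $Cyl(x,y)$ is the disjoint union of $V_x$ and $V_y$. If $v\in V_x$, Lemma \ref{lem;weights}$(ii)$ gives
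$$d(y,z)\leq d(y,v)+d(v,z)<d(x,y)+d(x,z)-2d(x,v)+4\ell,$$
that is, $d(x,v)<(y\cdot z)_x+2\ell$. In the same way, $w\in V_y$ satisfies $d(y,w)<(x\cdot z)_y+2\ell$, hence $d(x,w)>(y\cdot z)_x-2\ell$. By (\ref{eq;order}), $v$ comes before $w$.

So the modified path from $x$ to $y$ runs through $V_x$, crosses one edge, and runs through $V_y$. Its first part is also the first part of the modified path from $x$ to $z$, and likewise at the other corners. The sum of the three modified paths thus has norm at most $3$. Putting one vertex back into one path changes that path by a chain of norm at most $3$. This proves $(i)$.

For $(ii)$, choose a geodesic triangle on $x,y,z$. Only vertices in its $e$-neighborhood can be odd. For such a vertex $v$, let $h(v)$ be the largest of $(x\cdot y)_v$, $(y\cdot z)_v$ and $(z\cdot x)_v$.

\smallskip
{\it Claim 1: } $\Prob(v \mbox{ is odd})\leq C\lambda\theta^{h(v)}$.

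{\it Claim 2: } At most $C(u+1)$ of these vertices have $h(v)\leq u$.
\smallskip

The first claim is clear if $h(v)<\ell$, since an odd vertex has $U_v<\lambda$. Otherwise, say $h(v)=(y\cdot z)_v\geq\ell$. Then $v\notin Cyl(y,z)$, so $v$ can be odd only if $U_v$ lies between $\lambda f_{x,y}(v)$ and $\lambda f_{x,z}(v)$. Lemma \ref{lem;weights}$(iii)$ concludes.

For the second claim, let $v'$ be a point of the triangle that is $e$-close to $v$. Up to renaming the corners, $v'$ lies on $[x,y]$, between $x$ and the point $o$ with $d(x,o)=(y\cdot z)_x$. Then
$$h(v)\geq (y\cdot z)_v\geq (y\cdot z)_x-d(x,v)\geq d(v',o)-e.$$
So the vertices to be counted are $e$-close to one of three segments of length at most $2(u+e)$.

Summing over $v$, the two claims give $(ii)$. They also show that the probability that some odd vertex has $h(v)\geq t$ is at most $C\theta^{t/2}$.

For $(iii)$, let $t>R$ be an integer. If $(y\cdot z)_x\leq 3t$, set $v_x=x$. Otherwise, look for a mark $v_x$ on $[x,y]$ with
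$$t\leq (y\cdot z)_x-d(x,v_x)\leq 2t.$$
Vertices that are $3R$ apart are marks independently, so there is such a $v_x$ except with probability at most $(1-\lambda/2)^{\lfloor t/3R\rfloor}$. Choose $v_y$ and $v_z$ similarly. Outside an event of probability at most $C\exp(-\lambda t/C)$, these three vertices exist and no odd vertex has $h(v)\geq t$. Assume that this holds.

If $v_x\neq x$, then $v_x\in Cyl(x,y)$ by Lemma \ref{lem;weights}$(i)$. A vertex $w$ with $d(x,w)\leq d(x,v_x)$ has $(y\cdot z)_w\geq t$, so it is not in $Cyl(y,z)$ and it is not odd. It therefore lies in both of $Cyl(x,y)$ and $Cyl(x,z)$, or in neither. Hence $p(x,y)$ and $p(x,z)$ agree from $x$ to $v_x$, and these parts cancel in $Z$.

After cancelling at the three corners, what is left of $p(x,y)$ runs from $v_x$ to $v_y$. Along it, $d(x,\cdot)$ increases by at most $6t+2\ell\leq 7t$, so its length is at most $14t$ by (\ref{eq;order}). Thus $\length(Z)\leq 42t$, and $(iii)$ follows after enlarging $C$. $\square$

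\subsection{Filling}

We extend the canonical paths to a chain map. If $Y$ is a $q$-cycle with $q\geq1$, its restrictions $Y_j$ to the connected components of its support are cycles. Let $W_j$ be the vertex set of $Y_j$, and put
$${\rm cone}(Y)=\sum_j\frac{1}{|W_j|}\sum_{w\in W_j} w*Y_j,\qquad\mbox{where } w*\langle x_0,\dots,x_q\rangle=\langle w,x_0,\dots,x_q\rangle .$$
Then $\partial\,{\rm cone}(Y)=Y$, ${\rm cone}(-Y)=-{\rm cone}(Y)$ and $\|{\rm cone}(Y)\|\leq\|Y\|$. If $Y$ is the boundary of an oriented simplex, then ${\rm cone}(Y)$ is that simplex.

Define a random chain map $\phi:\Ch_*\to\Ch_*$ as follows. It is the identity on vertices, $\phi\langle x,y\rangle=p(x,y)$, and $\phi(\sigma)={\rm cone}(\phi(\partial\sigma))$ for each oriented simplex $\sigma$ of dimension at least $2$. The next observation allows us to control all degrees from degree $2$.

\begin{lemma}\label{lem;small}
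An integral $q$-cycle of norm at most $q+2$, with $q\geq 1$, is zero or is the boundary of an oriented simplex.
\end{lemma}

{\it Proof. } Let $s$ be a simplex of the support. Each of its $q+1$ facets lies in another simplex of the support, and these simplices are distinct. So the support has exactly $q+2$ simplices, with coefficients $\pm1$. Since $s$ was arbitrary, any two of them share a facet. Those other than $s$ have the form $(s\setminus\{u_i\})\cup\{w_i\}$, where $u_i$ ranges over $s$ and $w_i\notin s$. Two of these share a facet only if $w_i=w_j$. Hence the support is the boundary of a simplex, and the lemma follows. $\square$

\medskip

For a simplex $\sigma$ of dimension $n\geq 2$, let $N_\sigma$ and $\Lambda_\sigma$ be the sums of $N$ and of $\length(Z)$ over the triangles of $\sigma$.

\begin{lemma}\label{lem;phi}
One has $\E\|\phi(\sigma)\|\leq 1+C\lambda$ and $\|\phi(\sigma)\|\leq C\Lambda_\sigma$. Every simplex of $\phi(\sigma)$ has diameter at most $\Lambda_\sigma$.
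\end{lemma}

{\it Proof. } Suppose that $N_\sigma=0$. By Theorem \ref{theo;triangle}$(i)$ and Lemma \ref{lem;small}, $\phi$ sends each triangle of $\sigma$ to zero or to an oriented triangle. If the same holds for the faces of dimension $q$, and $\tau$ is a face of dimension $q+1$, then $\phi(\partial\tau)$ is an integral $q$-cycle of norm at most $q+2$, so $\phi(\tau)$ is zero or an oriented simplex. By induction, $\|\phi(\sigma)\|\leq1$.

In general, since coning does not increase norms, $\|\phi(\sigma)\|$ is at most $(n+1)!$ times the largest $\|Z\|$ over the triangles of $\sigma$. This gives $\|\phi(\sigma)\|\leq C\Lambda_\sigma$. Together with the previous case it also gives $\|\phi(\sigma)\|\leq 1+CN_\sigma$, and Theorem \ref{theo;triangle}$(ii)$ bounds the expectation.

Finally, consider the graph formed by the supports of the cycles $Z$ of the triangles of $\sigma$. We cone each component separately, so by induction on $n$ the vertices of any simplex of $\phi(\sigma)$ lie in a single component of this graph. Such a component has diameter at most $\Lambda_\sigma$. $\square$

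\medskip

Large simplices still occur in $\phi(\sigma)$, but they are rare enough for a crude subdivision to suffice.

\begin{lemma}\label{lem;trunc}
For each $D\geq 1$ there is an equivariant chain map $T:\Ch_*\to\Ch_*$, equal to the identity on $\Ch_*^D$, such that $T(\Ch_n)\subset\Ch_n^{D+n(\delta+1)}$ and $\|T\sigma\|\leq C\,({\rm diam}\,\sigma)^n$ for every simplex $\sigma$ of dimension $n\geq 1$.
\end{lemma}

{\it Proof. } We define $T$ by induction on $n$, so that in addition the vertices of $T\sigma$ are within $nt$ of those of $\sigma$, where $t={\rm diam}\,\sigma$. Assume $t>D$ and let $a$ be a vertex of $\sigma$. The reduced cycle $T(\partial\sigma)$ is supported in $B(a,nt)$.

Choose a geodesic from $a$ to each vertex $x$, and let $\rho_k(x)$ be its point at distance $\min\{k,d(a,x)\}$ from $a$. Thinness of triangles gives $d(\rho_k x,\rho_k y)\leq d(x,y)+\delta$. The map $\rho_0$ is constant and $\rho_{nt}$ is the identity on $B(a,nt)$. So the prisms between $\rho_k$ and $\rho_{k+1}$, for $0\leq k<nt$, add up to a filling of $T(\partial\sigma)$ in this ball. Its norm is at most $n^2t\,\|T(\partial\sigma)\|$, and diameters have increased by at most $\delta+1$.

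We make this choice for one simplex in each orbit, average it with the orientation signs over the finite stabilizer, and extend equivariantly. $\square$

\begin{prop}\label{prop;psi}
Let $n\geq 2$. There is a computable constant $C_0$ with the following property. For each integer $D\geq C_0$, with $\eta=C_0\log D/D$, there is an equivariant chain map $\Psi:\Ch_*\to\Ch_*$, equal to the identity in degree $0$, such that:
\begin{itemize}
\item[(i)] $\Psi(\Ch_n)\subset\Ch^D_n$, and $\Psi$ has norm at most $1+\eta$ in degree $n$;
\item[(ii)] if $d(x,y)\leq D/2$, then $\Psi\langle x,y\rangle-\langle x,y\rangle$ bounds a chain of $\Ch_2^D$ of norm at most $\eta\, d(x,y)$.
\end{itemize}
\end{prop}

{\it Proof. } Take $D$ so large that $D'=D-n(\delta+1)$ is at least $D/2+2e$, and let $T$ be given by Lemma \ref{lem;trunc} for $D'$. Set $\Psi(\sigma)=\E(T\phi(\sigma))$. This is a finite sum, because $\phi(\sigma)$ takes finitely many values. It is equivariant, because the construction commutes with translations and the law of $(U_v)$ is invariant.

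If $\sigma$ has dimension $n$, then $\Psi(\sigma)\in\Ch_n^D$. Lemmas \ref{lem;phi} and \ref{lem;trunc}, and then Theorem \ref{theo;triangle}$(iii)$, give
$$\|\Psi\sigma\|\ \leq\ 1+C\lambda+C\,\E\big(\Lambda_\sigma^{n+1}{\bf 1}_{\Lambda_\sigma>D/2}\big)\ \leq\ 1+C_1\lambda+C_1\lambda^{-n-2}\exp(-\lambda D/C_1)$$
for a computable $C_1\geq 1$. Choose $\lambda=(n+3)C_1\log D/D$, which is an allowed density once $D$ is large. The last term is then at most $C_1/D$, and $(i)$ follows.

If $d(x,y)\leq D/2$, the set $Cyl(x,y)\cup\{x,y\}$ has diameter at most $D'$, so $T$ fixes $p(x,y)$. The cone from $x$ fills $p(x,y)-\langle x,y\rangle$ with $|Cyl(x,y)|$ triangles, and $\E|Cyl(x,y)|\leq C\lambda\, d(x,y)$. This gives $(ii)$. $\square$

\section{Computing the two norms}\label{sec;compute}

Let $\overline\Ch_*$ and $\overline\Ch{}^D_*$ be the complexes of $G$-coinvariants, with the quotient norms. Simplices have finite stabilizers, so $\Ch_*$ is a projective resolution of $\R$ over $\R G$ and $\overline\Ch_*$ computes $H_*(G;\R)$. It gives the same seminorm as the bar complex, since forgetting the order of the vertices, and taking the signed average over all orders, are chain maps of norm one.

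For $\alpha\in H_n(G;\R)$, let $\|\alpha\|_D$ be the least norm of a cycle of $\overline\Ch{}^D_n$ representing $\alpha$. For $h\in[G,G]$, let $\Fill(h)$ be the infimum of the norms of the chains of $\overline\Ch_2$ with boundary $\langle 1,h\rangle$. Define $\Fill_D(h)$ in the same way with $\overline\Ch{}^D_2$. We write $|h|=d(1,h)$.

\begin{lemma}\label{lem;bavard}
For $h\in[G,G]$ one has $4\,\scl(h)-2\leq\Fill(h)\leq4\,\scl(h)+1$.
\end{lemma}

{\it Proof. } Let $\Fill'(h)$ be the filling norm of $h$ in the real bar complex. Bavard proved that $\Fill'(h^k)/k$ tends to $4\,\scl(h)$ (\cite{Ba}, see \cite[\S 2.5]{C1}). The chains $h^k$ and $k\cdot h$ differ by the boundary of $k-1$ triangles, so $|\Fill'(h)-4\,\scl(h)|\leq1$.

By the Hahn--Banach theorem, $\Fill'(h)$ is the supremum of $q(h)$ over the functions $q:G\to\R$ whose \emph{defect} $\sup_{a,b}|q(ab)-q(a)-q(b)|$ is at most $1$. Likewise $\Fill(h)$ is the supremum over those that also satisfy $q(a^{-1})=-q(a)$. Replacing $q(a)$ by $(q(a)-q(a^{-1}))/2$ does not increase the defect, and changes the values by at most $1$. Hence $\Fill(h)\leq\Fill'(h)\leq\Fill(h)+1$. $\square$

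\begin{prop}\label{prop;rate}
Let $n\geq2$, and let $D\geq C_0$ and $\eta=C_0\log D/D$ be as in Proposition \ref{prop;psi}. For every $\alpha\in H_n(G;\R)$,
$$\|\alpha\|\leq\|\alpha\|_D\leq(1+\eta)\|\alpha\|.$$
Taking $n=2$, for every $g\in[G,G]$ and $k\geq1$ with $2k|g|\leq D$,
$$\scl(g)-\frac1{2k}\ \leq\ \frac{\Fill_D(g^k)}{4k}\ \leq\ (1+\eta)\Big(\scl(g)+\frac1{4k}\Big)+\frac{\eta|g|}{4}.$$
\end{prop}

{\it Proof. } The map $\Psi$ is an endomorphism of a projective resolution over the identity of $\R$, so it induces the identity on $H_*(G;\R)$. Applying it to the cycles that represent $\alpha$ gives the first assertion.

Now apply $\Psi$ to a filling of $\langle1,g^k\rangle$, and correct the boundary by Proposition \ref{prop;psi}$(ii)$. We get
$$\Fill(g^k)\leq\Fill_D(g^k)\leq(1+\eta)\Fill(g^k)+\eta k|g|,$$
and Lemma \ref{lem;bavard} gives the second assertion. $\square$

\medskip

Theorem \ref{theo;compute} now follows.

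{\it Proof. } From a presentation of a hyperbolic group one can compute a constant $\delta$ and solve the word problem \cite{P}. So one can compute $C_0$. One can also write down $\overline\Ch{}^D_*$ in any range of degrees: it is finite dimensional in each degree, with an $\ell^1$-norm and integral boundary matrices. Thus $\Fill_D(g^k)$ is the value of an explicit rational linear program.

Let $z$ be the given cycle for $\alpha$. For $D$ beyond a computable bound, $z$ lies in $\overline\Ch{}_n^D$ and the Rips complex of parameter $D$ is contractible. Then $\overline\Ch{}^D_*\to\overline\Ch_*$ is an isomorphism on homology. So $\|\alpha\|_D$ is the minimum of $\|z+\partial b\|$ over $b\in\overline\Ch{}^D_{n+1}$, which is again a rational linear program.

Proposition \ref{prop;rate} turns these values into explicit intervals containing $\|\alpha\|$ or $\scl(g)$. Their lengths tend to $0$ as $D$ and $k$ tend to infinity. The algorithm stops when it finds one shorter than $\varepsilon$. $\square$

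\section{Irrational values}\label{sec;irr}

We use the following standard facts from \cite{C1}. Stable commutator length extends to a seminorm on the null-homologous real combinations of conjugacy classes, taken modulo the relations $h^k=k\cdot h$. It does not increase under homomorphisms. In the list below, surfaces are compact and oriented, have no disc or sphere components, and are mapped to a classifying space of the group.
\begin{itemize}
\item[(a)] If a surface $S$ has boundary $c$, then $\scl(c)\leq-\chi(S)/2$. If $c$ is a positive rational combination of elements of infinite order, then $\scl(c)$ is the infimum of $-\chi(S)/2m$ over the surfaces whose boundary components are positive powers of these elements and add up to $mc$.
\item[(b)] A homogeneous quasimorphism $q$ of defect $D(q)$ satisfies $q(c)\leq 2D(q)\,\scl(c)$.
\item[(c)] If $P$ is a connected surface with boundary and $\chi(P)<0$, then $\scl(\partial P)=-\chi(P)/2$ in $\pi_1(P)$.
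\item[(d)] If $g_1,g_2\in G$ have infinite order and $g_1+g_2$ is null-homologous, then in the free product $G*\langle u\rangle$ one has $\scl(g_1ug_2u^{-1})=\scl_G(g_1+g_2)+1/2$ \cite[Theorem 2.101]{C1}.
\end{itemize}

\subsection{A quasimorphism that detects frequencies}

Let $F$ be free on $a_1,\dots,a_r$, with $r\geq3$. Let $\psi$ be the automorphism
$$\psi(a_i)=a_1a_{i+1}\quad(i<r),\qquad\psi(a_r)=a_1,$$
and let $H=F\rtimes_\psi\langle t\rangle$. Let $\ab:F\to\mathbb{Z}^r$ be the abelianization and $M$ the matrix of $\psi$. Its characteristic polynomial is $X^r-X^{r-1}-\dots-1$. This polynomial is irreducible, and its roots other than $\beta$ have modulus less than $1$ \cite{Bra}. The eigenvector for $\beta$ whose coordinates add up to $1$ is
$$v=(\beta^{-1},\dots,\beta^{-r}).$$

\begin{lemma}\label{lem;H}
The group $H$ is torsion-free and hyperbolic, and $F$ has trivial image in $H_1(H;\R)$.
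\end{lemma}

{\it Proof. } The group is free-by-cyclic, hence torsion-free, and the last assertion holds because $1$ is not an eigenvalue of $M$. By \cite{Bri}, $H$ is hyperbolic if $\psi$ has no nontrivial periodic conjugacy class.

For $k\geq1$, the characteristic polynomial of $M^k$ is a power of an irreducible polynomial and has $\beta^k$ as a simple root, so it is irreducible. Hence no power of $\psi$ preserves the conjugacy class of a proper nontrivial free factor. If there were a periodic conjugacy class, a power of $\psi$ would then be induced by a homeomorphism of a compact surface with one boundary component \cite[Theorem 4.1]{BH}. If that surface were orientable, the spectrum of a power of $M$ would be invariant under inversion, which is impossible since $r\geq3$. If it were not, its boundary would give a nonzero vector fixed by a power of $M$, which is impossible too. $\square$

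\medskip

A word is \emph{positive} if it involves no inverse letter. For such a word, set $\Delta(w)=\ab(w)-|w|\,v$. This is additive under concatenation. We give $\R^r$ the $\ell^1$-norm.

\begin{defi}[Legal words]
A positive word is \emph{legal} if it is a subword of some $\psi^m(a_1)$, $m\geq 0$, and is \emph{illegal} otherwise.
\end{defi}

All the words $\psi^k(a_i)$, $k\geq 0$, are legal, since $a_i$ occurs in $\psi^{i-1}(a_1)$. The first point of the next lemma is classical, see \cite{R}.

\begin{lemma}\label{lem;legal}
\begin{itemize}
\item[(i)] $\Delta$ is bounded on legal words.
\item[(ii)] There is an integer $c$ such that, if $u$ is illegal and $z$ is positive of length $c$, then $\psi^k(uz)$ is illegal for all $k\geq0$.
\end{itemize}
\end{lemma}

{\it Proof. } The vector $\Delta(w)$ is the image of $\ab(w)$ by a linear map that kills $v$. So $\Delta(\psi^k(a_1))$ tends to $0$ exponentially. A prefix of $\psi^m(a_1)$ has the form $\psi(w)$ or $\psi(w)a_1$, with $w$ a prefix of $\psi^{m-1}(a_1)$. By induction it is a product of words $\psi^k(a_1)$ with distinct exponents $k$. Hence $\Delta$ is bounded on these prefixes, and therefore on all legal words.

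For $(ii)$, set $\Theta(w)=\psi(w)a_1$ for positive $w$. The letters of $w$ can be read off from the gaps between consecutive occurrences of $a_1$ in $\Theta(w)$. So if $\Theta(w)$ is a subword of $\Theta(w')$, then $w$ is a subword of $w'$. Also, $\Theta$ preserves the prefix relation.

Let $\pi_k$ be the image of the empty word by $\Theta^k$. Then $\Theta^k(w)=\psi^k(w)\pi_k$, and $\pi_k$ is a prefix of $\Theta^k(w)$ for every $w$. The length $|\pi_k|=\sum_{j<k}|\psi^j(a_1)|$ is $O(\beta^k)$, while each $|\psi^k(a_i)|$ is at least a fixed positive multiple of $\beta^k$. So there is $c$ such that $\pi_k$ is a prefix of $\psi^k(z)$ for all $k$, whenever $|z|=c$. Then $\Theta^k(u)$ is a prefix of $\psi^k(uz)$.

If $\psi^k(uz)$ is legal, it is a subword of $\psi^m(a_1)$ for some $m\geq k$, because each $\psi^m(a_1)$ is a prefix of the next. Then $\Theta^k(u)$ is a subword of $\Theta^k(\psi^{m-k}(a_1))$, and $u$ is legal. $\square$

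\begin{prop}\label{prop;qm}
There is a homogeneous quasimorphism $q$ on $H$ such that $q(w)\geq\|\Delta(w)\|$ for every positive word $w$.
\end{prop}

{\it Proof. } We start with a counting quasimorphism in the manner of Brooks \cite{Bro}. For $w\in F$, let $b(w)$ be the largest number of disjoint illegal subwords in the reduced form of $w$. For a product without cancellation, $b(ww')-b(w)-b(w')\in\{0,1\}$. So $w\mapsto b(w)-b(w^{-1})$ has defect at most $3$. Let $q_0$ be its homogenization.

For $k\geq 0$, the reduced form of $\psi^k(w)$ is a concatenation of at most $|w|$ pieces, each of which is legal or is the inverse of a legal word. An illegal subword cannot lie inside one piece. It follows that $|q_0(\psi^k(w))|\leq|w|$. We can therefore define $q_1(w)$ as a fixed Banach limit of this sequence. Then $q_1$ is a homogeneous quasimorphism on $F$, and it is invariant under $\psi$.

Let $w$ be positive. Remove from $w$ its shortest illegal prefix together with the next $c$ letters, and repeat as long as possible, say $j$ times. Each removed block, as well as the remainder, is a legal word followed by at most $c+1$ letters. So $\|\Delta(w)\|\leq K(j+1)$ for a constant $K$, by Lemma \ref{lem;legal}$(i)$. On the other hand $b(\psi^k(w))\geq j$ by Lemma \ref{lem;legal}$(ii)$, and $b(\psi^k(w)^{-1})=0$. Applying this to the powers of $w$ gives $q_0(\psi^k(w))\geq\|\Delta(w)\|/K$ for all $k$. Hence $Kq_1(w)\geq\|\Delta(w)\|$.

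Since $q_1$ is $\psi$-invariant, $wt^i\mapsto Kq_1(w)$ is a quasimorphism on $H$. Its homogenization $q$ agrees with $Kq_1$ on $F$. $\square$

\subsection{Proof of Theorem \ref{theo;irrational}}

Let $G_0=H*\langle x\rangle$ and $y_i=x^{-1}a_i$. On the affine hyperplane $\mathcal{A}=\{s\in\R^r:\sum s_i=1\}$, define
$$f(s)=\scl_{G_0}\Big(x+\sum_i s_i\,y_i\Big).$$
These chains are null-homologous by Lemma \ref{lem;H}. So $f$ is finite, convex and continuous.

\begin{prop}\label{prop;corner}
One has $f(v)=1/2$. There is $\kappa>0$ such that $f(s)\geq1/2+\kappa\|s-v\|$ for all $s\in\mathcal{A}$ with positive coordinates.
\end{prop}

{\it Proof. } Let $w=\psi^k(a_1)=a_{i_1}\cdots a_{i_m}$ and $s=\ab(w)/m$. The identity
$$w=(xy_{i_1}x^{-1})(x^2y_{i_2}x^{-2})\cdots(x^my_{i_m}x^{-m})\,x^m$$
gives a sphere with $m+2$ holes whose boundary is $m(x+\sum s_iy_i)-w$. Since $w$ is conjugate to $a_1$ in $H$, we get $f(s)\leq1/2+\scl_H(a_1)/m$. As $k$ tends to infinity, so does $m$, and $s$ tends to $v$. Hence $f(v)\leq1/2$.

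It remains to prove the lower bound, and we may assume $s$ rational. Let $S$ be a surface as in (a), with boundary $m(x+\sum s_iy_i)$, mapped to the wedge of a $K(H,1)$ and a circle. Make the map transverse to a point $o$ of the circle other than the base point. If the preimage of $o$ contains closed curves, compress $S$ along them and discard the closed components. No disc component appears, since $x$ and the $y_i$ have infinite order, and $-\chi(S)$ does not increase.

The preimage of $o$ now consists of arcs. The boundary of $S$ crosses $o$ positively $m$ times, along powers of $x$, and negatively $m$ times, along powers of the $y_i$. So there are $m$ arcs, and each joins a crossing of one kind to a crossing of the other. Cutting along them gives a surface $S'$, mapped to $K(H,1)$, with $\chi(S')=\chi(S)+m$.

Along a boundary component of $S'$, the pieces of $\partial S$ come alternately from a power of $x$ and from a power of some $y_i$. A piece of the first kind is trivial in $H$, and a piece of the second kind reads $a_i$. So the boundary components of $S'$ read nonempty positive words $w_j$, with $\sum_j\ab(w_j)=ms$. In particular no component of $S'$ is a disc. By (a), (b) and Proposition \ref{prop;qm},
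$$-\chi(S')\,D(q)\ \geq\ \sum_j q(w_j)\ \geq\ \Big\|\sum_j\Delta(w_j)\Big\|\ =\ m\|s-v\|.$$
Thus $D(q)>0$, and $-\chi(S)/2m\geq1/2+\kappa\|s-v\|$ with $\kappa=1/(2D(q))$. $\square$

\medskip

We now enlarge the group so that $s$ is free to vary, at a small cost. Fix an integer $L\geq1/\kappa$. For each $i<r$, let $P_i$ be a torus with two holes. Attach its two oriented boundary curves to a $K(G_0,1)$, by annuli, along $y_i^{L}$ and $y_r^{-L}$. Let $G_1$ be the fundamental group of the resulting graph of spaces.

Its vertex groups are torsion-free and hyperbolic. Its edge groups are infinite cyclic, hence quasiconvex in the vertex groups. In the Bass--Serre tree, every segment of length $3$ has a vertex of type $P_i$ in its interior, and two distinct edges at such a vertex have stabilizers with trivial intersection. So the action is acylindrical. By the combination theorem \cite{BF} (see \cite{K} for this form), $G_1$ is hyperbolic. It is also torsion-free.

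The next lemma is a case of a formula of Chen and Heuer \cite{CH}.

\begin{lemma}\label{lem;glue}
$\displaystyle \scl_{G_1}(x+y_r)=\inf_{s\in\mathcal{A}}\Big(f(s)+\frac1L\sum_{i<r}|s_i|\Big).$
\end{lemma}

{\it Proof. } For $s\in\mathcal{A}$ we have $x+\sum s_iy_i=x+y_r+\sum_{i<r}s_i(y_i-y_r)$, and the surface $P_i$ shows that $\scl_{G_1}(y_i-y_r)\leq1/L$. So the left side is at most the right side.

Conversely, let $S$ be a surface as in (a), with boundary $m(x+y_r)$ mapped into the $K(G_0,1)$. Make it transverse to the core circles of the annuli. As before, compress the curves of the preimage that map with degree zero, and discard the closed components. Cutting along the remaining curves then creates no disc.

The boundary of the part of $S$ over $P_i$ is null-homologous in $P_i$, so it equals $-m_i\,\partial P_i$ for some integer $m_i$. By (a) and (c), this part has $-\chi/2\geq|m_i|$. The part over the $K(G_0,1)$ has boundary $m(x+\sum s_iy_i)$, where $s\in\mathcal{A}$ and $s_i=Lm_i/m$ for $i<r$. It has $-\chi/2\geq mf(s)$. Adding these inequalities and dividing by $m$ gives the result. $\square$

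\medskip

We can now conclude. By Proposition \ref{prop;corner} and the choice of $L$, the function in Lemma \ref{lem;glue} has a local minimum at $v$. It is convex, so this minimum is global. Since $\beta^{r+1}=2\beta^r-1$, we have $\sum_{i<r}v_i=1-\beta^{-r}=\beta-1$. Therefore
$$\scl_{G_1}(x+y_r)=\frac12+\frac{\beta-1}{L}.$$
The group $G_1*\langle u\rangle$ is torsion-free and hyperbolic, and by (d) its element $g=xuy_ru^{-1}$ has $\scl(g)=1+(\beta-1)/L$. $\square$

\end{document}
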